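\documentclass[twoside]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}

\begin{document}

\title{Chern ratios of threefolds with a given fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Miyaoka--Yau inequality is asymptotically sharp for simply connected smooth projective threefolds with ample canonical bundle. More generally, the fundamental group can be prescribed to be that of any smooth projective variety, and the slopes $c_1^3/c_1c_2$ are still dense in $[1/2,8/3]$. This extends to dimension three the theorems of Roulleau--Urz\'ua and Troncoso--Urz\'ua on surfaces.
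\end{abstract}

\section*{Introduction}

By a theorem of Yau \cite{Ya}, a smooth complex projective variety $X$ of dimension $n$ with ample canonical bundle satisfies
$$K_X^n\le \frac{2(n+1)}{n}\,K_X^{n-2}c_2(X),$$
and equality forces $X$ to be a quotient of the ball. In particular, the inequality is strict if $X$ is simply connected. It is natural to ask whether the constant can then be lowered.

For surfaces this question was open for a long time. Sommese \cite{So} showed that the slopes $c_1^2/c_2$ of minimal surfaces of general type are dense in $[1/5,3]$, using surfaces with infinite fundamental groups. Moishezon and Teicher \cite{MT} found simply connected surfaces of slope greater than $2$. Finally, Roulleau and Urz\'ua \cite{RU} proved that the slopes of simply connected surfaces are dense in $[2,3]$, so the constant $3$ is optimal. Troncoso and Urz\'ua \cite{TU} deduced density in $[1,3]$ for every prescribed projective fundamental group.

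The geography of threefolds goes back to Hunt \cite{Hu1}. One attaches to a threefold $X$ with ample canonical bundle the point
$$\gamma(X)=\left(\frac{c_1^3}{c_1c_2},\ \frac{c_3}{c_1c_2}\right)\in\RR^2$$
and asks which points occur. The first coordinate is called the \emph{slope} of $X$. It is at most $8/3$, and ball quotients give the point $(8/3,1/6)$. The best understood simply connected examples are complete intersections (see \cite{Ch} and \cite{SXZ}), and their slopes are less than $2$. The root covers used in \cite{RU} were studied in dimension three by Torres-Nova \cite{To}. There one meets the difficulty that a threefold of general type need not have a smooth minimal model. As far as we know, it has remained open whether simply connected threefolds can approach the bound $8/3$. We show that they can.

\begin{theorem}\label{main}
Let $Y$ be a smooth projective variety, for example a point. Let $\mathcal T_Y$ be the class of smooth projective threefolds $X$ such that $K_X$ is ample and $\pi_1(X)\simeq\pi_1(Y)$, and let $R_Y\subset\RR^2$ be the closure of $\gamma(\mathcal T_Y)$.
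\begin{enumerate}
\item The point $(8/3,1/6)$ belongs to $R_Y$. Moreover, it is a limit of interior points of $R_Y$.
\item Every number in $[1/2,8/3]$ is a limit of slopes of threefolds in $\mathcal T_Y$.
\end{enumerate}
\end{theorem}

The proof starts from a compactified ball quotient $W$ with an action of a finite group $G$, such that $W/G$ is birational to $(\PP^1)^3$ and $W$ maps onto an abelian threefold. Pulling back by multiplication by $m$, we get \'etale covers $W_m\to W$ for which $W_m/G$ is still birational to $(\PP^1)^3$. The polarization $H$ of $(\PP^1)^3$ is now smaller than $K_{W_m}$ by a factor of order $m^2$. This use of isogenies is modelled on the surface constructions of Hirzebruch \cite{Hi} and of \cite{RU}.

We then replace root covers by general complete intersections in $(W_m\times P)/G$, where $P$ is a fixed $G$-variety. Their equations have degree only $O(m)$ with respect to $H$, so the Chern ratios hardly change. We make them pass through $O(m^2)$ fixed points, where we perform weighted blow-ups. These points kill the unwanted part of the fundamental group, and they are sparse enough for the canonical bundle to stay ample.

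Complete intersections that avoid the fixed points of a finite group occur in the Godeaux--Serre construction and in \cite{KV}. Complete intersections with classes near the boundary of the nef cone, combined with Lefschetz theorems, are used in \cite{TU} and \cite{La}.

Section 1 collects three standard tools. We construct $W$ in Section 2 and its covers $W_m$ in Section 3. Section 4 carries out the main construction, and in Section 5 we deduce Theorem \ref{main} by taking double covers.

\subsection*{Notation}

Varieties are irreducible and defined over $\CC$, and $\pi_1$ is the topological fundamental group. We write line bundles additively and often omit pull-backs. We set $\omega=e^{2\pi i/3}$. The point $\gamma(X)$ can be computed from either $T_X$ or $\Omega_X$, and we use $\Omega_X$.

Let $V^\circ$ be a dense Zariski open subset of a smooth variety $V$, and let $F$ be a divisorial component of $V\setminus V^\circ$. A \emph{meridian} of $F$ is the boundary of a small disc transversal to $F$ at a smooth point of $V\setminus V^\circ$. The map $\pi_1(V^\circ)\to\pi_1(V)$ is surjective, and its kernel is normally generated by one meridian of each such $F$.

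\section{Preliminaries}

\subsection{A Lefschetz theorem}

We use the following case of \cite[Part II, Theorem 1.2]{GM}.

\begin{theorem}\label{GM}
Let $V^\circ$ be a smooth variety and let $\psi:V^\circ\to\PP^N$ be a morphism with finite fibres. If $\Lambda\subset\PP^N$ is a general linear subspace of codimension at most $\dim V^\circ-2$, then $\psi^{-1}(\Lambda)$ is connected and $\pi_1(\psi^{-1}(\Lambda))\to\pi_1(V^\circ)$ is an isomorphism.
\end{theorem}

\begin{lemma}\label{lefschetz}
Let $V$ be a smooth variety of dimension greater than $3$, and let $\psi:V\to\PP^N$ be a morphism with finite fibres on a dense open subset $V^\circ$. Let $X$ be the preimage of a general linear subspace of codimension $\dim V-3$. Then $X$ is a smooth connected threefold. If $X$ meets every divisorial component of $V\setminus V^\circ$, then $\pi_1(X)\to\pi_1(V)$ is an isomorphism.
\end{lemma}

\begin{proof}
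Stratify $V\setminus V^\circ$ by smooth varieties so that the strata of codimension one consist of smooth points of $V\setminus V^\circ$. By Bertini's theorem, $X$ is smooth of pure dimension $3$ and transversal to all strata. So $X^\circ=X\cap V^\circ$ is dense in $X$. By Theorem \ref{GM}, $X$ is connected and $\pi_1(X^\circ)\simeq\pi_1(V^\circ)$. We obtain surjections
$$\pi_1(V^\circ)\longrightarrow\pi_1(X)\longrightarrow\pi_1(V).$$
If $X$ meets a divisorial component $F$, then $X\cap F$ is a surface. The strata of codimension at least two meet $X$ in dimension at most one. Hence $X$ meets the open stratum of $F$ transversally, and a meridian of $F$ dies in $\pi_1(X)$. If this holds for all $F$, the second surjection is injective.
\end{proof}

\subsection{An ampleness criterion}

\begin{lemma}\label{ample}
Let $\beta:\hat Z\to Z$ be a birational morphism of normal projective varieties. Assume that its exceptional locus is a disjoint union of $\QQ$-Cartier prime divisors $F_i$, each contracted to a point, and that $-F_i|_{F_i}$ is ample. Let $L_1,L_2$ be $\QQ$-line bundles on $Z$ such that $L_1$ is ample and $\beta^*L_2-\sum b_iF_i$ is nef. Then $\beta^*(L_1+L_2)-\sum d_iF_i$ is ample whenever $0<d_i\le b_i$ for all $i$.
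\end{lemma}

\begin{proof}
For small $\epsilon>0$ the class $\beta^*L_1-\epsilon\sum F_i$ is ample and $\epsilon<d_i$ for all $i$. It suffices to show that $\beta^*L_2-\sum(d_i-\epsilon)F_i$ is nef. It is positive on curves contained in some $F_i$. On any other curve its degree is at least that of $\beta^*L_2-\sum b_iF_i$.
\end{proof}

\subsection{Weighted blow-ups}\label{weighted}

Let $q$ be a point of a smooth variety $Z$ of dimension $n$. Fix regular parameters $u_1,\dots,u_n$ at $q$ and weights $a_1,\dots,a_n\in\{1,2,3\}$, of which exactly $n_1\ge1$ are equal to $1$. Let $\beta:\hat Z\to Z$ be the weighted blow-up. Its exceptional divisor is $F=\PP(a_1,\dots,a_n)$, and $-6F$ is Cartier and $\beta$-ample. We call a point of $F$ \emph{bad} if all homogeneous coordinates of weight $1$ vanish there. The bad points form a closed set of dimension $n-1-n_1$.

If $a_j=1$, then $\hat Z$ is smooth along the part of $F$ where the $j$-th homogeneous coordinate is non-zero. The functions $u_j$ and $u_i/u_j^{a_i}$, $i\ne j$, are \'etale coordinates there, and $F$ is given by $u_j=0$. We need the following facts.

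\begin{enumerate}
\item[(W1)] Let $\fb\subset\cO_{Z,q}$ be an ideal whose elements have weighted order at least $6$. Assume that for every $i$ it contains an element with initial form $u_i^{6/a_i}$. These forms have no common zero on $F$, so $\fb\cO_{\hat Z}=\cO(-6F)$. Consequently, $\hat Z$ is the normalization of the blow-up of $\fb$.
\item[(W2)] An automorphism $g$ fixing $q$ with $g^*u_i=\omega^{a_i}u_i$ for all $i$ fixes $F$ pointwise. In the above charts it multiplies $u_j$ by $\omega$ and fixes the other coordinates.
\item[(W3)] In the above charts the forms $du_i/u_j^{a_i}$, $1\le i\le n$, are a basis of $\Omega_{\hat Z}(\log F)$. So away from the bad points we have
$$\Omega_{\hat Z}(\log F)/\beta^*\Omega_Z\simeq\bigoplus_{i=1}^n\cO(a_iF)/\cO .$$
\end{enumerate}

\section{Ball quotients over an abelian threefold}

Let $E$ be the elliptic curve $y^3=x(x-1)$ with the origin at infinity. The map $x:E\to\PP^1$ is the quotient by $\mu_3$, which acts by group automorphisms, and it is branched over $0,1,\infty$. We set
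$$A=E^3,\qquad T=A/\mu_3^3=(\PP^1)^3,\qquad H=\cO_T(1,1,1),$$
and we also write $x:A\to T$ for the quotient map.

Let $\Delta_1,\dots,\Delta_{12}\subset T$ be the nine \emph{coordinate divisors} $x_i=0,1,\infty$ and the three \emph{diagonals} $x_i=x_j$. Let $\Delta$ be their union, and put $U=T\setminus\Delta$ and $T'=T\setminus\mathop{\rm Sing}\Delta$. Sending a point to $(x_1,x_2,x_3,0,1,\infty)$ identifies $U$ with the moduli space of six distinct ordered points on $\PP^1$. It also identifies $T'$ with an open subset of the moduli space $Q$ of six ordered points, no three of which coincide.

The next theorem is the case of six weights $1/3$ in the uniformization theorem of Deligne and Mostow \cite{DM}. See also \cite[Chapter 3]{Hu2}, where $Q$ appears as the smooth locus of the Segre cubic.

\begin{theorem}\label{DM}
There is a non-cocompact arithmetic lattice $\Gamma\subset{\rm PU}(3,1)$ and an isomorphism of algebraic varieties $\Gamma\backslash\BB^3\simeq Q$. The map $\BB^3\to Q$ is unramified over $U$, and it has ramification index $3$ over each of the fifteen divisors where two points coincide.
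\end{theorem}

We also use the theory of toroidal compactifications (see \cite{AMRT}, \cite{Mu} and \cite[Section 2]{BT}). For a neat subgroup $\Gamma_0\subset\Gamma$ of finite index, $\Gamma_0\backslash\BB^3$ has a canonical smooth projective compactification $W_0$ with the following properties.
\begin{itemize}
\item The boundary $D_0=\sum D_{0,i}$ is a disjoint union of abelian surfaces with anti-ample normal bundles. Contracting them to points gives the Baily--Borel compactification, and $K_{W_0}+D_0$ is the pull-back of an ample $\QQ$-line bundle on it.
\item By Mumford's proportionality theorem, the Chern numbers of $\Omega_{W_0}(\log D_0)$ satisfy $(c_1^3:c_1c_2:c_3)=(16:6:1)$.
\item A normal subgroup $\Gamma_1\subset\Gamma_0$ of finite index gives a finite Galois cover of the compactifications. Its ramification index over $D_{0,i}$ is the order of a meridian of $D_{0,i}$ in $\Gamma_0/\Gamma_1$. In $\Gamma_0$ these meridians have infinite order.
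\end{itemize}

\begin{proposition}\label{W}
For every $\epsilon>0$ there exist a smooth projective threefold $W$, a finite group $G$ of order divisible by $3^9$ acting faithfully on $W$, a surjection $G\to\mu_3^3$, and an equivariant surjective morphism $\alpha:W\to A$ with the following properties. Put $f=x\circ\alpha:W\to T$.
\begin{enumerate}
\item $K_W$ is ample, and $\gamma(W)$ is within $\epsilon$ of $(8/3,1/6)$.
\item Over $T'$ the morphism $f$ is the quotient by $G$, and over $U$ the action is free. The stabilizer of a point $w$ over $\Delta\cap T'$ is generated by an element $g_w$ of order $3$ acting on the cotangent space with eigenvalues $\omega,1,1$.
\item For each $j$, the elements $g_w$ with $f(w)\in\Delta_j\cap T'$ form a conjugacy class $C_j$, and $C_j\cap C_j^{-1}=\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
The ball is simply connected, so by Theorem \ref{DM} the kernel of $\pi_1(U)\to\Gamma$ is normally generated by cubes of meridians. Hence $H_1(U,\ZZ/3)\simeq(\ZZ/3)^9$ is a quotient of $\Gamma$. Fix a neat normal subgroup $\Gamma_0\subset\Gamma$ of finite index with trivial image in this quotient.

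Let $\Gamma_1\subset\Gamma_0$ be a normal subgroup of finite index in $\Gamma$. Let $W$ be the toroidal compactification of $\Gamma_1\backslash\BB^3$, and put $G=\Gamma/\Gamma_1$. Let $r_i$ be the ramification index of $W\to W_0$ over $D_{0,i}$. Since $\Gamma$ is residually finite, we can make all $r_i$ as large as we wish.

Let $D$ be the boundary of $W$. Then $\Omega_W(\log D)$ is the pull-back of $\Omega_{W_0}(\log D_0)$, and $c(\Omega_W)=c(\Omega_W(\log D))(1-D)$. So $c(\Omega_W)$ is the pull-back of
$$c(\Omega_{W_0}(\log D_0))\Big(1-\sum_i\frac{1}{r_i}D_{0,i}\Big).$$
Therefore $\gamma(W)$ tends to $(8/3,1/6)$ as all $r_i\to\infty$. For small $b>0$ the class $\frac12(K_{W_0}+D_0)-bD_0$ is ample. By Lemma \ref{ample}, $K_{W_0}+D_0-\sum D_{0,i}/r_i$ is ample once all $r_i\ge1/b$, and then $K_W$ is ample. This proves (1).

The restriction of $x:A\to T$ to $U$ is a connected $\mu_3^3$-torsor. By the choice of $\Gamma_0$, it is a quotient of the $G$-torsor over $U$ contained in $\Gamma_1\backslash\BB^3$. This gives a surjection $G\to\mu_3^3$ and an equivariant dominant rational map $\alpha:W\dashrightarrow A$. It is a morphism because $W$ is smooth and $A$ is an abelian variety. The preimage of $T'\subset Q$ in $\Gamma_1\backslash\BB^3$ is finite over $T'$ and dense in $f^{-1}(T')$, so it equals $f^{-1}(T')$. Now (2) follows from Theorem \ref{DM}.

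The element $g_w$ is locally constant on $f^{-1}(\Delta_j\cap T')$, and $G$ permutes the components of this surface transitively. So these elements form one conjugacy class. Their image in $H_1(U,\ZZ/3)$ is, up to sign, the class of a meridian of $\Delta_j$. This class is non-zero, because one of the units $x_i$, $x_i-1$, $x_i-x_k$ on $U$ has a simple zero or pole along $\Delta_j$. Thus $g_w$ and $g_w^{-1}$ have different images in an abelian quotient of $G$, which proves (3).
\end{proof}

\section{Pull-backs by isogenies}

From now on we fix data as in Proposition \ref{W}, and we put $h=f^*H$. We call an integer $m$ \emph{admissible} if $m=m_1m_2$, where
$$m_1=k|G|+1,\qquad m_2=(k+1)|G|+1$$
for some $k\ge1$. The numbers $m_1$, $m_2$ and $|G|$ are pairwise coprime, $m\equiv1\pmod 3$, and $m_2^2=O(m)$.

Multiplication by $m$ on $E$ commutes with $\mu_3$. So it descends to a map $\phi_m:\PP^1\to\PP^1$ of degree $m^2$, which fixes $0$, $1$ and $\infty$. We also write $\phi_m$ for the product map $T\to T$. Set
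$$W_m=\{(w,z)\in W\times A:\ \alpha(w)=mz\}$$
with the diagonal action of $G$. Define $p_m:W_m\to W$ and $f_m:W_m\to T$ by $p_m(w,z)=w$ and $f_m(w,z)=x(z)$. Then $\phi_m\circ f_m=f\circ p_m$.

Let $T'_m=\phi_m^{-1}(T')$. Its complement in $T$ has codimension two, so it is simply connected. Put $\Delta_{m,j}=\Delta_j$ if $\Delta_j$ is a coordinate divisor, and $\Delta_{m,j}=\phi_m^{-1}(\Delta_j)$ if $\Delta_j$ is a diagonal. In both cases $\phi_m(\Delta_{m,j})=\Delta_j$, so the twelve sets $\Delta_{m,j}\cap T'_m$ are pairwise disjoint. Let $U_m\subset T'_m$ be the complement of their union.

\begin{lemma}\label{Wm}
Let $m$ be admissible.
\begin{enumerate}
\item $W_m$ is connected, $p_m$ is \'etale of degree $m^6$, and $p_m^*h=m^2f_m^*H$.
\item Over $T'_m$ the morphism $f_m$ is the quotient by $G$, and over $U_m$ the action is free. The stabilizer of a point $w\in W_m$ over $\Delta_{m,j}\cap T'_m$ is generated by an element $g_w\in C_j$ acting on the cotangent space with eigenvalues $\omega,1,1$. In particular, $\Delta_{m,j}\cap T'_m$ is smooth.
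\item For each $j$ there is a set $S_j\subset\Delta_{m,j}\cap T'_m$ of at most $m^2$ points that meets every irreducible component of $\Delta_{m,j}$, and such that $\cI_{S_j}(m_2^2H)$ is globally generated.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The index of $\alpha_*\pi_1(W)$ in $\pi_1(A)$ divides $\deg\alpha=|G|/27$, so it is prime to $m$. Hence $W_m$ is connected. The other assertions are clear, since $\phi_m^*H=m^2H$.

(2) Over $T'_m$ the morphism $f_m$ is finite, $G$-invariant and of degree $|G|$, so it is the quotient map. The stabilizer of $(w,z)$ is the subgroup of $G_w$ fixing $z$.

If $f(w)$ lies on a diagonal, then $\mu_3^3$ acts freely at $\alpha(w)$. So $G_w$ acts trivially on $A$, and the stabilizer is $G_w$. If $f(w)$ lies on a divisor $x_i=0,1,\infty$, then $G_w$ maps onto the inertia group of $\alpha(w)$, which is the $i$-th factor of $\mu_3^3$. So the stabilizer is $G_w$ if $x(z_i)\in\{0,1,\infty\}$, and it is trivial otherwise. The statement about eigenvalues holds because $p_m$ is \'etale and equivariant.

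(3) For a coordinate divisor we take any one point of $\Delta_j\cap T'_m$. Now let $\Delta_j$ be a diagonal, say $x_1=x_2$. Choose $u,v\in E$ with $(x(mu),x(mu),x(mv))\in T'$, and set
$$S_j=x(u+E[m_1])\times x(u+E[m_2])\times\{x(v)\}.$$
The map $\phi_m$ sends $S_j$ to the chosen point, so $S_j\subset\Delta_{m,j}\cap T'_m$. The components of $\Delta_{m,j}$ are the images of the surfaces $z_1-z_2=\tau$ in $A$, where $\tau\in E[m]$. Since $E[m]=E[m_1]\oplus E[m_2]$, each of them meets $S_j$. Finally, $S_j$ is a product of three subsets of $\PP^1$, of sizes at most $m_1^2$, $m_2^2$ and $1$. So it has at most $m^2$ points, and its ideal is generated by three binary forms of degree at most $m_2^2$.
\end{proof}

\section{Complete intersections through fixed points}

By a \emph{cubic} we mean a homogeneous polynomial $\Phi(c_1,c_2,c_3,\eta)$ of degree $3$, where $\deg c_i=i$ and $\deg\eta=1$. Given a total Chern class $c$ and a divisor class $\eta$, we write $\Phi(c,\eta)$ for its value.

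\begin{theorem}\label{construction}
Let $Y$ be a smooth projective variety. There exist a constant $\delta>0$ and, for every admissible $m$, a smooth projective threefold $X_m$ with a surjective morphism $X_m\to T$ such that:
\begin{enumerate}
\item $\pi_1(X_m)\simeq\pi_1(Y)$;
\item $K_{X_m}$ is ample;
\item for every cubic $\Phi$ we have
$$\int_{X_m}\Phi\big(c(\Omega_{X_m}),m^2H\big)=\delta m^6\int_W\Phi\big(c(\Omega_W),h\big)+O(m^5).$$
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: data independent of $m$.}
Let $\PP$ be the space of lines in the regular representation $\CC[G]$. An eigenspace of an element $g\ne1$ has dimension at most $|G|/2$. So $G$ acts freely on an open set $\PP^\circ\subset\PP$ whose complement has codimension at least $4$. In particular, $\PP^\circ$ is simply connected. We let $G$ act trivially on $Y$ and set
$$P=\PP\times Y,\qquad P^\circ=\PP^\circ\times Y,\qquad e=\dim P.$$
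Note that $e\ge6$.

For each $j$ choose $g_j\in C_j$, and choose a point $y_j\in P$ whose first coordinate is the line spanned by $1+g_j+g_j^2$. Its stabilizer is $\langle g_j\rangle$. Choose regular parameters $u_1,\dots,u_e$ at $y_j$ and weights $a_i\in\{1,2,3\}$ such that $g_j^*u_i=\omega^{a_i}u_i$. Exactly $|G|/3$ of these weights are equal to $1$. We transport the parameters to every point $y$ of the orbit $Gy_j$. The same relations then hold at $y$ for the unique element $g_y\in C_j$ fixing $y$.

Let $\fc_j\subset\cO_{P/G}$ be the ideal of functions whose pull-backs have weighted order at least $6$ at $y_j$. The completed local ring of $P/G$ at the image of $y_j$ is the ring of $g_j$-invariants in $\hat\cO_{P,y_j}$. So $\fc_j$ contains a germ with initial form $u_i^{6/a_i}$ for every $i$. Choose a very ample line bundle $M_0$ on $P/G$ such that all $\fc_j(M_0)$ are globally generated and $K_P+M_0$ is ample on $P$. Put $M=13M_0$ and
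$$\delta=\frac1{|G|}\int_PM^e .$$

\medskip
\emph{Step 2: the linear system.}
Fix an admissible $m$ and sets $S_j$ as in Lemma \ref{Wm}. On $T\times P/G$ we consider the ideal and the line bundle
$$\fb=\prod_{j=1}^{12}\big(\cI_{S_j}^2+\fc_j\big),\qquad L=tH+M,\qquad\hbox{where }t=24m_2^2+1=O(m).$$
The factors of $\fb$ have disjoint finite zero sets. Each factor becomes globally generated after twisting by $2m_2^2H+M_0$. So $\fb(L-H-M_0)$ is globally generated. Since $H+M_0$ is very ample, the sections of $\fb(L)$ generate this sheaf and define an immersion into some $\PP^N$ away from the zeros of $\fb$.

Let $Z=W_m\times P$ with the diagonal action of $G$. The zeros of $\fb\cO_Z$ are the points $q=(w,y)$ with $f_m(w)\in S_j$ and $y\in Gy_j$ for some $j$. We call them \emph{centres}. There are at most $12|G|^2m^2$ of them.

Let $q=(w,y)$ be a centre. Choose regular parameters $v_1,v_2,v_3$ on $T$ at $f_m(w)$ such that $v_1$ is an equation of $\Delta_{m,j}$. By Lemma \ref{Wm}(2), there is a function $u_0$ at $w$ such that $g_w^*u_0=\omega u_0$, the function $v_1$ is $u_0^3$ times a unit, and $u_0,v_2,v_3$ are regular parameters at $w$. We give them the weights $1,3,3$. Together with $u_1,\dots,u_e$ they form a weighted system of parameters at $q$. We denote its $e+3$ weights by $a_{q,i}$.

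Let $\beta:\hat Z\to Z$ be the weighted blow-up of all centres, with exceptional divisors $F_q$, and put $F=\sum F_q$. The ideal $\fb\cO_Z$ satisfies the assumptions of (W1) at each centre. So $\hat Z$ is the normalized blow-up of this $G$-invariant ideal, and $G$ acts on $\hat Z$. Moreover, the sections of $\fb(L)$ define a $G$-invariant morphism $\hat\psi:\hat Z\to\PP^N$ with
$$\hat\psi^*\cO(1)=\hat L:=\beta^*L-6F.$$

\medskip
\emph{Step 3: the threefold.}
The stabilizer of a centre $q=(w,y)$ is $\langle g_w\rangle\cap\langle g_y\rangle$. We denote its order by $n_q$. Both $g_w$ and $g_y$ lie in $C_j$, so $g_w\ne g_y^{-1}$ by Proposition \ref{W}(3). Hence either $n_q=1$, or $n_q=3$ and $g_w=g_y$. In the second case this element acts as in (W2). Every point of $S_j$ lies below a centre with $n_q=3$, since for given $w$ we can choose $y\in Gy_j$ with $g_y=g_w$.

Let $B\subset\hat Z$ be the union of the strict transform of $W_m\times(P\setminus P^\circ)$ and of the bad points of all $F_q$. It is closed and $G$-invariant. Since $P\setminus P^\circ$ has codimension at least $4$ and at least three weights at each centre are equal to $1$, we have $\dim B\le e-1$. The variety $\hat Z\setminus B$ is smooth. The group $G$ acts freely on it, except along the divisors $F_q$ with $n_q=3$, where the stabilizer is generated by a reflection. Therefore
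$$V=(\hat Z\setminus B)/G$$
is smooth. Let $\rho:\hat Z\setminus B\to V$ be the quotient map, and let $\psi:V\to\PP^N$ be induced by $\hat\psi$.

Take a general linear subspace $\Lambda\subset\PP^N$ of codimension $e$. It misses $\hat\psi(B)$. So $\hat X=\hat\psi^{-1}(\Lambda)$ is a projective scheme contained in $\hat Z\setminus B$, of class $\hat L^e$. We define
$$X_m=\psi^{-1}(\Lambda)=\hat X/G .$$
On the open set
$$V^\circ=\big(f_m^{-1}(U_m)\times P^\circ\big)/G\subset V$$
the map $\psi$ has finite fibres. So $X_m$ is a smooth connected projective threefold by Lemma \ref{lefschetz}. As $M$ is ample on $P$ and $\dim P=e$, the threefold $\hat X$ meets $\{w\}\times P$ for general $w$. Thus $\hat X\to W_m$ and $X_m\to T$ are surjective.

\medskip
\emph{Step 4: the fundamental group.}
A divisorial component of $V\setminus V^\circ$ comes either from a divisor of $W_m$ or from some $F_q$. The threefold $X_m$ meets the components of the first kind because $\hat X\to W_m$ is surjective. It meets those of the second kind because $\hat L$ is ample on $F_q$ and $\dim F_q=e+2$. By Lemma \ref{lefschetz} we have $\pi_1(X_m)\simeq\pi_1(V)$.

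The variety $V^\circ$ is a fibre bundle over $U_m\times Y$ with simply connected fibre $\PP^\circ$. So we have a surjection
$$\pi_1(U_m)\times\pi_1(Y)=\pi_1(V^\circ)\longrightarrow\pi_1(V).$$
Let $D$ be an irreducible component of some $\Delta_{m,j}$. By Lemma \ref{Wm}(3) and Step 3, there is a centre $q$ with $n_q=3$ lying over a point $p\in D$. At a general point of $F_q$, the function $u_0$ is an equation of $F_q$. So $u_0^3$, and hence also $v_1$, is a local equation of the image of $F_q$ in $V$. A meridian of this divisor therefore maps to a small loop near $p$ that winds once around $D$, and to a contractible loop in $Y$. This shows that the meridian of $D$ in $\pi_1(U_m)$ dies in $\pi_1(V)$.

Since $T'_m$ is simply connected, these meridians normally generate $\pi_1(U_m)$. So $\pi_1(Y)\to\pi_1(V)$ is surjective. The projection $V\to Y$ gives it a left inverse, which proves (1).

\medskip
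\emph{Step 5: Chern classes and ampleness.}
Let $\bar F\subset V$ be the reduced image of $F\setminus B$. It is a smooth divisor, and on $\hat Z\setminus B$ we have
$$\rho^*\bar F=\sum n_qF_q,\qquad \rho^*\Omega_V(\log\bar F)=\Omega_{\hat Z}(\log F).$$
We also have $c(\Omega_V)=c(\Omega_V(\log\bar F))(1-\bar F)$. The conormal bundle of $X_m$ in $V$ is $\psi^*\cO(-1)^{\oplus e}$. By (W3), the pull-back of $c(\Omega_{X_m})$ to $\hat X$ is therefore the restriction of the class
\begin{equation}\label{chern}
\hat c=\beta^*c(\Omega_Z)\cdot(1-\hat L)^{-e}\cdot\prod_q\Big((1-n_qF_q)\prod_i(1+a_{q,i}F_q)\Big)\in H^*(\hat Z,\QQ).
\end{equation}
Its part of degree one is
$$\beta^*(K_Z+eL)-\sum_q d_qF_q,\qquad d_q=6e+n_q-\sum_ia_{q,i}.$$
We have $e+3\le\sum_ia_{q,i}\le3(e+3)$ and $e\ge6$, so
$$0<3e-8\le d_q\le5e\le6(e-1).$$
The line bundle $K_Z+L=(K_{W_m}+tH)+(K_P+M)$ is ample on $Z$, and $(e-1)\hat L$ is nef. Applying Lemma \ref{ample} with $L_1=K_Z+L$ and $L_2=(e-1)L$, we see that the degree one part of $\hat c$ is ample. As $\hat X\to X_m$ is finite and surjective, this proves (2).

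\medskip
\emph{Step 6: Chern numbers.}
By Step 5 we have
$$|G|\int_{X_m}\Phi\big(c(\Omega_{X_m}),m^2H\big)=\int_{\hat Z}\hat L^e\,\Phi(\hat c,m^2H).$$
The divisors $F_q$ are disjoint, and $F_q\cdot\beta^*\theta=0$ for every class $\theta$ of positive degree on $Z$. So the right hand side is the sum of a main term, obtained by setting all $F_q$ equal to zero, and of one multiple of $F_q^{e+3}$ for each centre. By (\ref{chern}), the contribution of a centre depends only on $\Phi$, $e$, $n_q$ and the weights, so it is bounded independently of $m$. The centres thus contribute $O(m^2)$ in total.

By Lemma \ref{Wm}(1), all classes in the main term are pulled back from $W\times P$. It equals $m^6\Psi(t/m^2)$, where
$$\Psi(s)=\int_{W\times P}(M+sh)^e\;\Phi\Big(c(\Omega_W)\,c(\Omega_P)\,(1-M-sh)^{-e},\,h\Big)$$
is a polynomial independent of $m$. The product of $M^e$ with any class of positive degree on $P$ vanishes. Hence
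$$\Psi(0)=\delta|G|\int_W\Phi\big(c(\Omega_W),h\big).$$
Since $t/m^2=O(1/m)$, this proves (3).
\end{proof}

\section{Double covers and density}

Let us set
$$\kappa(z)=\frac{1-z}{1-2z}=1+z+2z^2+4z^3+\cdots .$$

\begin{lemma}\label{double}
Let $X$ be a smooth projective threefold with ample canonical bundle and a surjective morphism to $T$. For every integer $s\ge1$ there is a finite double cover $X'\to X$ such that $X'$ is smooth, $K_{X'}$ is ample, $\pi_1(X')\simeq\pi_1(X)$, and $c(\Omega_{X'})$ is the pull-back of $c(\Omega_X)\kappa(sH)$.
\end{lemma}

\begin{proof}
Let $V$ be the total space of the line bundle $sH$ on $X$, with tautological section $\xi$. The sections $\xi^2$, $b\xi$ and $c$, where $b\in H^0(T,sH)$ and $c\in H^0(T,2sH)$, define a morphism from $V$ to a projective space. It has finite fibres over the open subset of $X$ on which $X\to T$ is quasi-finite.

The preimage $X'$ of a general hyperplane has an equation $\xi^2+b\xi+c=0$, so it is a finite double cover of $X$. In particular, it meets every divisor of $V$ that comes from $X$. By Lemma \ref{lefschetz}, it is smooth and connected, and $\pi_1(X')\simeq\pi_1(V)\simeq\pi_1(X)$. We have $c(\Omega_V)=c(\Omega_X)(1-sH)$, and the conormal bundle of $X'$ is $-2sH$. This gives the formula for $c(\Omega_{X'})$. It shows that $K_{X'}$ is the pull-back of the ample class $K_X+sH$.
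\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $W$ as in Proposition \ref{W} for a small $\epsilon$. The threefolds $X_m$ of Theorem \ref{construction} belong to $\mathcal T_Y$, and $\gamma(X_m)\to\gamma(W)$. So $\gamma(W)\in R_Y$. Letting $\epsilon\to0$, we get $(8/3,1/6)\in R_Y$.

To prove (2), fix a real number $\tau>0$ and apply Lemma \ref{double} to $X_m$ with $s=\lceil\tau m^2\rceil$. We obtain threefolds $X'_m\in\mathcal T_Y$. By Theorem \ref{construction}(3), their invariants $K^3$ and $Kc_2$, divided by $2\delta m^6$, converge to the numerator and the denominator of
$$\sigma(\tau)=\frac{(K_W+\tau h)^3}{(K_W+\tau h)\big(c_2(W)+\tau K_Wh+2\tau^2h^2\big)}.$$
The numerator is positive, and so is the denominator, by Yau's inequality for the $X'_m$. Thus $\sigma$ is continuous on $[0,\infty)$, and $\sigma(0)$ is the slope of $W$. Since $h^3>0$, we have $\sigma(\tau)\to1/2$ as $\tau\to\infty$. Hence every number strictly between $1/2$ and $\sigma(0)$ is a limit of slopes of threefolds in $\mathcal T_Y$. Letting $\epsilon\to0$ gives (2).

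It remains to find interior points of $R_Y$. For parameters $\tau_1,\tau_2$, let $r(\tau_1,\tau_2)\in\PP^2$ be the point $(c_1^3:c_1c_2:c_3)$ formed from the class
$$c(\Omega_W)\,\kappa(\tau_1h)\,\kappa(\tau_2h).$$
We regard $\RR^2$ as the real chart $c_1c_2\ne0$ of $\PP^2$. Then $r$ is a rational map with $r(0,0)=\gamma(W)$. Applying Lemma \ref{double} twice and arguing as above, we see that $r(\tau_1,\tau_2)\in R_Y$ for all real $\tau_1,\tau_2>0$.

Put $(\tau_1,\tau_2)=(\lambda u,\lambda(1-u))$ and let $\lambda\to\infty$. The limit of $r$ is $(1:2-3p:4-10p)$, where $p=u(1-u)$. So the Zariski closure of the image of $r$ contains the line
$$8c_1^3-10c_1c_2+3c_3=0 .$$
This line does not pass through $(16:6:1)$, so for small $\epsilon$ it does not contain $r(0,0)$. The closure of the image is irreducible, hence $r$ is dominant. Its Jacobian is then non-zero on a dense subset of the positive quadrant. The images of such points are interior points of $R_Y$, and they come arbitrarily close to $\gamma(W)$. Letting $\epsilon\to0$ finishes the proof of (1).
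\end{proof}

\begin{remark}
The numbers $K_{X_m}c_2(X_m)$ tend to infinity with $m$. So for any $Y$, no inequality of the form $K_X^3\le a\,K_Xc_2(X)+b$ with $a<8/3$ holds on $\mathcal T_Y$.
\end{remark}

\begin{remark}
Theorem \ref{main} does not describe all of $R_Y$, and it says nothing about slopes below $1/2$. The corresponding question in dimension $n\ge4$ is also not answered here. For that, our method would need an $n$-dimensional substitute for Proposition \ref{W}, and we do not know one.
\end{remark}

\end{document}
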